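\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}%
{\begin{trivlist}\item[\hspace*{\labelsep}{\it Proof.\/}]}%
{\hfill$\Box$\end{trivlist}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\FSP}{\mathit{OPT}_{FSP}}
\newcommand{\SCH}{\mathit{OPT}_{S}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}

\title{\bf Strip Packing Is Harder than Bin Packing:\\
A Square-Root Threshold for the Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bin packing can be approximated in polynomial time with a polylogarithmic
additive error. We show that strip packing cannot, unless $P=NP$, and we
determine the exact exponent of its additive error. For rectangles of height
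at most 1 we prove two results.
(1) A deterministic polynomial-time algorithm finds a packing of height
$\OPT+O(\sqrt{\OPT})$. The best previous bound was
$\OPT+O(\sqrt{\OPT\log\OPT})$.
(2) For every $\epsilon>0$ it is NP-hard to achieve height
$\OPT+\OPT^{1/2-\epsilon}$, even if all rectangles have the same height and
the same width up to a factor $1+\epsilon$. The same construction gives,
unconditionally, an additive gap of $\OPT^{1/2-\epsilon}$ for the
configuration LP, whose gap for bin packing is $O(\log\OPT)$.
Consequently an AFPTAS for strip packing can have the additive term
$O(1/\epsilon)$, and no smaller power of $1/\epsilon$ is possible unless
$P=NP$. All the bounds also hold for scheduling rigid parallel jobs.
\end{abstract}

\section{Introduction}
An instance of strip packing is a list of rectangles whose sides have length
at most 1. They must be placed, without rotation or overlap, in a vertical
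strip of width 1, so that the packing is as low as possible. When all heights
equal 1, this is bin packing.

Han, Iwama, Ye and Zhang \cite{HIYZ} asked how much is lost when the heights
are allowed to differ. They showed that offline nothing is lost in the
asymptotic ratio: after batching the rectangles into slips of a common height
$c$, one can run any bin packing algorithm and keep its ratio. The strongest
results on bin packing, however, concern the {\em additive} error, and
batching does not preserve them. It wastes up to one unit of height in every
$c$, while each extra bin costs $c$. We show that a loss of this kind is
unavoidable, and we find its exponent.

\paragraph{Previous results.}
For bin packing, Fernandez de la Vega and Lueker \cite{VL81} gave an
asymptotic approximation scheme. Karmarkar and Karp \cite{KK82} rounded the
configuration LP with $O(\log^2\OPT)$ extra bins, and Hoberg and Rothvoss
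\cite{HR17} reduced this to $O(\log\OPT)$ with a randomized algorithm.
Recently every constant additive error was shown to be NP-hard \cite{OAI26},
and Doron-Arad \cite{DA26} obtained a lower bound of $\Omega(\log^*\OPT)$ for
both the hardness and the LP gap.

For strip packing, Kenyon and R\'emila \cite{KR00} gave an asymptotic fully
polynomial time approximation scheme (AFPTAS) with height
$(1+\epsilon)\OPT+O(\epsilon^{-2})$. Sviridenko \cite{S12} and Bougeret et
al.~\cite{BDJRT} reduced the additive term to
$O(\epsilon^{-1}\log\epsilon^{-1})$, which yields
$\OPT+O(\sqrt{\OPT\log\OPT})$. Jansen and Solis-Oba \cite{JS09} achieved
$(1+\epsilon)\OPT+1$, but not in time polynomial in $1/\epsilon$. The lower
bounds on the absolute ratio, $3/2$ from Partition and $5/4$ for
pseudo-polynomial algorithms \cite{HJRS}, use instances with a bounded
optimum. To our knowledge, the only unbounded additive lower bounds were those
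inherited from bin packing. So an algorithm of Karmarkar--Karp quality for
strip packing had not been excluded.

\paragraph{Our contributions.}
We prove that the right exponent is $1/2$. Our main result is that an additive
error of $\OPT^{1/2-\epsilon}$ is NP-hard (Theorem~\ref{th:hard}). The hard
instances look almost like bin packing instances: they have a constant number
of heights, all within a factor $1+\epsilon$ of each other. The same
construction gives an LP gap of $\OPT^{1/2-\epsilon}$ with no complexity
assumption (Theorem~\ref{th:gap}). On the positive side, we round the LP with
an additive error of $O(\sqrt{\OPT})$ (Theorem~\ref{th:alg}), which removes
the logarithm from \cite{BDJRT,S12}.

\paragraph{Main ideas.}
The algorithm uses the fact that a horizontal cut through a fractional packing
costs only its length. We halve the configurations recursively and apply the
linear grouping of \cite{VL81} to the halves. Deeper levels need more cuts,
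but their cuts are shorter, and the losses form a geometric series. Treating a
set of narrow items as one item is in the spirit of the containers
of~\cite{HR17}.

The lower bound uses the fact that stacks of rectangles with distinct prime
heights rarely end together. We choose the widths so that every nearly full
horizontal line spells a word of an error-correcting code. To change the word,
many stacks must end at the same height. Hence a tight packing changes its
word only rarely, unless it pays for a gap that realigns the stacks. This
keeps about $\sqrt{\OPT}$ copies of an NP-hard matching problem apart, and a
tight packing has to solve one of them. The tools are classical: the encoding
of constraints in digits \cite{GJ79}, parity checks of Reed--Solomon type, a
Gray code, and Behrend's convexity argument \cite{B46}.

\paragraph{Additive error and relaxations.}
We write $w(R)$ and $h(R)$ for the width and height of a rectangle $R$, and
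$w(S)$ for the total width of a set $S$. For a list $L$, $\OPT(L)$ is the
least height of a packing. The {\em additive error} of an algorithm $A$ is
$A(L)-\OPT(L)$, where $A(L)$ is the height it uses.

We need two relaxations. A {\em schedule} fixes only the vertical positions:
$R$ occupies a height interval $[y,y+h(R))$ with $y\ge0$, and the total width
at each height is at most the width of the strip. This is the scheduling of
rigid parallel jobs, $P|size_j|C_{\max}$, and its optimum is $\SCH(L)$. In a
{\em fractional packing} the rectangles may first be cut horizontally into
{\em slices}. Its optimum $\FSP(L)$ is the value of the configuration LP
\cite{KR00}. We have
\[
  \area(L)\le \FSP(L)\le \SCH(L)\le \OPT(L).
\]

\section{The upper bound}

\noindent{\bf Bundles and boxes.} A {\em bundle} is a nonempty sequence of
slices of equal height, placed side by side. Its width is the sum of their
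widths. A {\em box} is a rectangular region of the strip, of any positive
height. Bundles, slices or rectangles are {\em stacked} into a box if each of
them is at most as wide as the box and their total height is at most its
height. Bundles and slices may be cut horizontally whenever this is
convenient.

We use two known results. The first is the LP algorithm of \cite{KK82},
applied to fractional strip packing as in \cite{KR00}. The second is the area
bound for Next Fit Decreasing Height (NFDH) \cite{CGJT80}.

\begin{lemma}\label{lem:known}
(i) A list $L$ of at most $n$ rectangles with widths at least $1/n$ can be
sliced and arranged, in polynomial time, into polynomially many bundles of
width at most $1$ and total height at most $\FSP(L)+1$.

(ii) NFDH packs any list $L$ within height $2\,\area(L)+1$.
\end{lemma}

The cost of returning from slices to whole rectangles is the total width of
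the boxes. The proof is the forest argument of Lenstra, Shmoys and Tardos
\cite{LST90}.

\begin{lemma}\label{lem:whole}
Suppose that $L$ can be sliced and stacked into a set $B$ of boxes, except for
slices of total area at most $\Delta$. Then in polynomial time we can stack
whole rectangles into $B$ so that the remaining rectangles have area at most
$\Delta+w(B)$.
\end{lemma}
\begin{proof}
Add an artificial box $b_0$ of width 1 and unbounded height. Take a variable
$t_{R,b}\ge0$ whenever $w(R)\le w(b)$, and minimize $\sum_R w(R)t_{R,b_0}$
subject to
\[
 \sum_b t_{R,b}=h(R)\quad(R\in L),\qquad \sum_R t_{R,b}\le h(b)\quad(b\in B).
\]
The optimum is at most $\Delta$. The support of an optimal vertex is a forest
on rectangles and boxes, since along a cycle we could alternately add and
subtract a small amount, in either direction. Root each tree at a box, using
$b_0$ for the tree that contains it.

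A rectangle with just one neighbor is assigned to that box. Those assigned to
$b_0$ have area at most $\Delta$. Every other rectangle $R$ has a child
$b\in B$, and its area is at most $w(R)\le w(b)$. Different rectangles have
different children, so these rectangles have area at most $w(B)$.
\end{proof}

The next lemma describes one level of the recursion.

\begin{lemma}\label{lem:refine}
Suppose that bundles of total height at most $X/\omega$ are stacked into a set
$B$ of disjoint boxes, each of width at most $\omega$. Let $G\ge1$ be an
integer. In time polynomial in $G$ and the input size we can find disjoint
boxes inside those of $B$, divided into two sets $B'$ and $B''$, such that
\begin{itemize}
\item[(i)] $w(B')+w(B'')\le w(B)+2G\omega$ and $|B'|+|B''|\le3(|B|+2G)$;
\item[(ii)] every box of $B'$ has width at most $\omega/2$;
\item[(iii)] after discarding slices of area at most $2X/G$, the rest is
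arranged into bundles of total height at most $2X/\omega$ stacked into $B'$,
and single slices stacked into $B''$.
\end{itemize}
\end{lemma}
\begin{proof}
The {\em middle} of a bundle is the first slice at which the accumulated width
exceeds half the width of the bundle. The nonempty parts to its left and right
are the {\em sides}. The middles have width at most $\omega$ and total height
at most $X/\omega$. The sides are bundles of width at most $\omega/2$ and
total height at most $2X/\omega$.

Treat the two families separately, ignoring an empty one. Sort the family by
nonincreasing width and divide it into $G$ consecutive groups of equal total
height, cutting members where necessary. For a group $\gamma$, let $h(\gamma)$
be its total height and $v(\gamma)$ its least width. The first group of each
family has area at most $X/G$.

A {\em pattern} for a box $b$ is a multiset $\pi$ of at most three groups with
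$\sum_\gamma\pi(\gamma)v(\gamma)\le w(b)$, where $\pi(\gamma)$ is the
multiplicity of $\gamma$. Consider the system
\[
 \sum_\pi t_{b,\pi}=h(b)\ \ \mbox{for all }b\in B,\qquad
 \sum_{b,\pi}\pi(\gamma)\,t_{b,\pi}=h(\gamma)\ \ \mbox{for all }\gamma,
 \qquad t\ge0 .
\]
It is feasible. Indeed, cut the given bundles until every middle and every
side lies in a single group. Each bundle then defines a pattern for its box,
and unused height is given to the empty pattern.

Compute a basic solution, which has at most $|B|+2G$ positive variables. Cut
each box $b$ into layers of heights $t_{b,\pi}>0$. Every box has at least one
layer, so the layers have total width at most $w(B)+2G\omega$. In a layer with
pattern $\pi$, place side by side one new box of width $v(\gamma)$ for each
occurrence of a group $\gamma$ in $\pi$. The new boxes for groups of sides
form $B'$, and those for groups of middles form $B''$. This gives (i) and
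(ii).

The new boxes for $\gamma$ have width $v(\gamma)$ and total height
$h(\gamma)$. So the {\em next} group of the same family can be stacked into
them, with a cut whenever a box becomes full. Only the first group of each
family is left, and we discard it. This gives (iii).
\end{proof}

Our algorithm $R\&P$ (Refine and Pack) handles a list $L$ of $n$ rectangles in
three stages.

\vskip 2mm\noindent{\bf Stage 1} - {\em Relaxing}. Set aside the rectangles of
width less than $1/n$. Their area is at most 1. Apply
Lemma~\ref{lem:known}(i) to the others, and stack the resulting bundles into
one box of width 1 and height $X\le\FSP(L)+1$.

\vskip 2mm\noindent{\bf Stage 2} - {\em Refining}. For $l=0,1,2,\dots$, as
long as there are bundles, apply Lemma~\ref{lem:refine} with $\omega=2^{-l}$
and $G=G_l=\lceil 2^{l/2}\sqrt X\,\rceil$. Declare the boxes of $B''$
{\em final}, and continue with $B'$ and its bundles.

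\vskip 2mm\noindent{\bf Stage 3} - {\em Packing}. Fill the final boxes by
Lemma~\ref{lem:whole}. Pack all remaining rectangles above height $X$ by NFDH.

\begin{theorem}\label{th:alg}
Algorithm $R\&P$ runs in polynomial time, and for every list $L$,
\[
  R\&P(L)\le \FSP(L)+28\sqrt{\FSP(L)}+42 .
\]
\end{theorem}
\begin{proof}
Every bundle has width at least $1/n$, so round $l$ takes place only if
$2^l\le n$. Since $\sum_{l\ge0}2^{-l/2}<7/2$, the area discarded in Stage 2 is
at most $\sum_l2X/G_l\le7\sqrt X$. By Lemma~\ref{lem:refine}(i), the final
boxes have total width at most
\[
  1+\sum_l 2^{1-l}G_l\le 7\sqrt X+5 .
\]
By Lemma~\ref{lem:whole}, the rectangles passed to NFDH, including those set
aside in Stage 1, have area at most $14\sqrt X+6$. The total height is
therefore at most $X+28\sqrt X+13$, and the stated bound follows from
$X\le\FSP(L)+1$.

There are $O(\log n)$ rounds, and $G_l=O(n)$. Each round multiplies the number
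of boxes and bundles by at most a constant and adds $O(G_l)$ more, so these
numbers stay polynomial. All new widths are sums of input widths. Each round
multiplies the common denominator of the heights by $G_l$ and by the
determinant of a matrix of polynomial size with entries in $\{0,1,2,3\}$. Thus
all numbers have polynomial length.
\end{proof}

Since $28\sqrt x\le\epsilon x+196/\epsilon$, one packing serves for all
$\epsilon$ at once.

\begin{corollary}\label{cor:afptas}
For all $L$ and $\epsilon>0$ we have
$R\&P(L)\le(1+\epsilon)\FSP(L)+196/\epsilon+42$.
\end{corollary}

\section{The lower bound}
Fix $\epsilon\in(0,1/2)$ and an integer $r\ge4/\epsilon$, and put
\[
  d=r^2,\qquad k=d+r,\qquad K=k+3r,\qquad \Gamma=2^{k+r+4}.
\]
Constants hidden in asymptotic notation depend only on $r$. We work with
integer widths and heights in a strip of integer width $W$, and rescale at the
end.

\vskip 2mm\noindent{\bf The matching problem.} A {\em matching instance}
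consists of three multisets $A_1,A_2,A_3$ of $n$ integers each, with total sum
zero. Let $\mu_s(a)$ be the multiplicity of $a$ in $A_s$. A {\em matching} is
a multiset of triples $(a_1,a_2,a_3)$ with $a_1+a_2+a_3=0$, in which each
value $a$ occurs at most $\mu_s(a)$ times in position $s$. It is {\em perfect}
if it has $n$ triples. Deciding whether a perfect matching exists is Numerical
3-Dimensional Matching, with the target subtracted from $A_3$. It is
NP-complete even if the numbers are written in unary \cite[problem
SP16]{GJ79}. A {\em double matching} is a perfect matching of the instance in
which all multiplicities are doubled.

Taking disjoint copies gives the following lemma. Its proof, and that of
Lemma~\ref{lem:address}, are in the appendix.

\begin{lemma}\label{lem:copies}
A matching instance in unary can be transformed in polynomial time into
another one in unary, with $n$ nonzero integers in each $A_s$, such that
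\begin{itemize}
\item[(i)] if the old instance has a perfect matching, so does the new one,
and likewise for a double matching;
\item[(ii)] if the old instance has no perfect matching, every matching of the
new one has at most $n-4\Gamma$ triples;
\item[(iii)] if $a_s\in A_s\cup\{0\}$ for $s=1,2,3$, $a_1+a_2+a_3=0$, and some
$a_s$ is $0$, then all three are $0$.
\end{itemize}
\end{lemma}

From now on $A_1,A_2,A_3$ is the new instance. Let $q$ be an integer that is
at least $n$, at least the absolute value of every element, and at least a
sufficiently large constant depending on $r$. Put
\[
   P=q^r,\qquad m=q^d=P^r,\qquad Z=2^rq .
\]
By the prime number theorem there are distinct primes $p_1,\dots,p_k$ in
$[P,(1+1/r)P]$. These will be the heights. Let $T=p_1\cdots p_r$, so that
$m\le T\le(2P)^r$.

\vskip 2mm\noindent{\bf Codewords and addresses.} A vector
$\bz\in\mathbb{Z}^k$ is a {\em codeword} if
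\begin{equation}\label{eq:code}
   \sum_{i=1}^k z_i\,i^t=0\qquad(t=0,\dots,r-1).
\end{equation}
Any $r$ columns of this system form a nonsingular Vandermonde matrix. Hence
distinct codewords differ in at least $r+1$ positions.

\begin{lemma}\label{lem:address}
In time polynomial in $q$ we can list distinct codewords
$\bz^1,\dots,\bz^m\in[-Z,Z]^k$ with the following properties. For $j<m$, the
difference $\bz^{j+1}-\bz^j$ has entries of absolute value at most $2^r$ and
vanishes outside an interval $I_j=\{g_j,\dots,g_j+r\}$, where
$1\le g_j\le d$. Each value $g$ equals $g_j$ for at most $q^{d-g+1}$
indices~$j$.
\end{lemma}
We call these $m$ codewords {\em addresses}.

\vskip 2mm\noindent{\bf The rectangles.} There are $K$ classes of rectangles,
numbered $0,\dots,K-1$ in any order.
\begin{itemize}
\item For $1\le i\le k$, a rectangle of the {\em counter} class $C_i$ has
height $p_i$ and carries an integer {\em digit} $z\in[-Z,Z]$.
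\item For $s\in\{1,2,3\}$ and $1\le i\le r$, a rectangle of the {\em data}
class $D_{s,i}$ has height $p_i$ and carries a {\em label}
$a\in A_s\cup\{0\}$. The rectangles of $D_{1,1},D_{2,1},D_{3,1}$ are called
{\em heads}. A head also carries an address.
\end{itemize}
Each rectangle $R$ has $4r-1$ {\em check values} $c_0(R),\dots,c_{4r-2}(R)$,
in the following order. Unspecified values are zero.
\begin{enumerate}
\item The value $c_0(R)$ is $2^\kappa$, where $\kappa$ is the number of the
class of $R$.
\item There is one check for each $t=0,\dots,r-1$. Its value is $z\,i^t$ on a
rectangle of $C_i$ with digit $z$.
\item There is one check for each pair $(s,i)$ with $2\le i\le r$. On a
rectangle with label $a$, its value is $a$ in class $D_{s,1}$ and $-a$ in
class $D_{s,i}$.
\item The last check has value $a$ on every head with label $a$.
\end{enumerate}
All check values have absolute value at most $M=2^Kk^rZ$. Put
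\[
 Q=8KM,\qquad \Lambda=Q^{k+2},\qquad U=\Lambda Q^{4r-1},
\]
\[
 f_i(z)=z^2+zQ^{i+1},\qquad f(\bz)=\sum_{i=1}^kf_i(z_i).
\]
Let $e(R)=-3f_i(z)$ for a rectangle of $C_i$ with digit $z$, let $e(R)=f(\bu)$
for a head with address $\bu$, and let $e(R)=0$ otherwise. The widths of the
rectangles and of the strip are
\[
  w(R)=U+\Lambda\sum_{t=0}^{4r-2}c_t(R)Q^t+e(R),\qquad
  W=KU+\Lambda(2^K-1).
\]
Note that $Q=\Theta(q)$, that $|e(R)|\le2kZQ^{k+1}\le MQ^{k+1}$, and that
$|\sum_tc_t(R)Q^t|\le2MQ^{4r-2}$. Therefore
\begin{equation}\label{eq:sizes}
 |e(R)|\le\frac{\Lambda}{8K},\qquad |w(R)-U|\le\frac{3U}{8K},\qquad
 0\le W-KU\le\frac U{8K},\qquad W=\Theta(q^{d+5r+1}).
\end{equation}

A set of rectangles is {\em proper} if it satisfies four conditions. It has
exactly one member in each class. Its digits form a codeword $\bz$, called its
{\em counter vector}. For each $s$, its members in $D_{s,1},\dots,D_{s,r}$
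have a common label $a_s$. Finally, $a_1+a_2+a_3=0$.

\begin{lemma}\label{lem:rows}
(i) Every set $S$ with $W-\Lambda/2<w(S)\le W$ is proper.

(ii) A proper set has width exactly $W$ if and only if the addresses of its
three heads all equal its counter vector.
\end{lemma}
\begin{proof}
We use the fact that if $\sum_t x_tQ^t=0$ with integers $|x_t|<Q$, then every
$x_t$ is zero.

(i) By (\ref{eq:sizes}), any $K+1$ rectangles have width at least $KU+U/4>W$,
and any $K-1$ have width at most $KU-5U/8<W-\Lambda/2$. So $|S|=K$. Writing
$c_t(S)$ and $e(S)$ for sums over $S$, we get
\[
  w(S)-W=\Lambda\Big(\sum_tc_t(S)Q^t-(2^K-1)\Big)+e(S),
  \qquad |e(S)|\le\Lambda/8 .
\]
The integer in parentheses must be zero. Since $(K+1)M<Q$, it follows that
$c_0(S)=2^K-1$ and $c_t(S)=0$ for $t\ge1$. If two members of $S$ had the same
class, merging their terms would write $2^K-1$ as a sum of $K-1$ powers of
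two, which is impossible. So each class occurs once. The other checks are
exactly the other three conditions.

(ii) Let $\bz$ be the counter vector and $\bu^1,\bu^2,\bu^3$ the addresses.
Then
\[
  w(S)-W=\Big(\sum_s\|\bu^s\|^2-3\|\bz\|^2\Big)
   +\sum_{i=1}^kQ^{i+1}\Big(\sum_su^s_i-3z_i\Big).
\]
This is zero if all $\bu^s$ equal $\bz$. Conversely, suppose that it is zero.
The first term has absolute value at most $3kZ^2<Q^2$, and the second is a
multiple of $Q^2$, so both vanish. As $6Z<Q$, we also get $\sum_s\bu^s=3\bz$.
Hence $\sum_s\|\bu^s-\bz\|^2=\sum_s\|\bu^s\|^2-3\|\bz\|^2=0$.
\end{proof}

\noindent{\bf The list $L$.} Put $V=(2P)^{r+1}$ and $H=3Vm$. Let $\tau_0=0$
and $\tau_m=H$. For $0<j<m$, let $\tau_j$ be the least multiple of
$\prod_{i\in I_j}p_i$ that is at least $3Vj$. Then $\tau_j-\tau_{j-1}\ge2V$
for all $j$.

We describe $L$ by a {\em blueprint} with one column for each class. A column
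starts at height 0 and consists of rectangles of its class, one directly above
another, until height $H$ is reached or passed. Digits, addresses and labels
are assigned as follows.
\begin{itemize}
\item A rectangle of $C_i$ whose bottom lies in $[\tau_{j-1},\tau_j)$ has
digit $z^j_i$.
\item A head is {\em exceptional} if its bottom is within distance $2kP$ of
some $\tau_j$ with $0<j<m$. Its address is then whichever of $\bz^j,\bz^{j+1}$
has the smaller value of $f$ (the first in case of a tie). Any other head with
bottom in $[\tau_{j-1},\tau_j)$ has address $\bz^j$.
\item For each $j=1,\dots,m$, take $n$ consecutive {\em working intervals} of
length $T$, starting at the first multiple of $T$ that is at least
$\tau_{j-1}+V/2$. In the $l$-th of them, the rectangles of
$D_{s,1},\dots,D_{s,r}$ are labeled with the $l$-th element of $A_s$. All
other labels are 0.
\end{itemize}
The last rule is well defined because $p_1,\dots,p_r$ divide $T$. Since
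$(n+1)T\le V$, the working intervals for $j$ lie in
$[\tau_{j-1}+V/2,\,\tau_j-V/2]$, so all their heads have address $\bz^j$.
Thus the multiset $L$ does not depend on how the $A_s$ are ordered, and
\begin{equation}\label{eq:supply}
 \begin{array}{c}
 \mbox{for $a\ne0$, the heads of $D_{s,1}$ with label $a$ and address $\bz^j$}\\
 \mbox{have total height $\mu_s(a)\,T$.}
 \end{array}
\end{equation}
The list has $\Theta(H/P)=\Theta(m^2)$ rectangles and can be written down in
time polynomial in $q$.

If $z_i^{j+1}\ne z_i^j$, then $p_i$ divides $\tau_j$. So at every height in
$[\tau_{j-1},\tau_j)$ the digits form the vector $\bz^j$. The three heads at
any height have a common address. At a height below $H$ with digit vector
$\bz$, address $\bu$ and labels $a_1,a_2,a_3$, the blueprint therefore has
total width
\begin{equation}\label{eq:blue}
   W+\Lambda Q^{4r-2}(a_1+a_2+a_3)-3\big(f(\bz)-f(\bu)\big).
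\end{equation}
Here $f(\bz)\ge f(\bu)$ always, and $\bz=\bu$ unless the heads are
exceptional.

\begin{lemma}\label{lem:area}
$\area(L)\ge W(H-1)$.
\end{lemma}
\begin{proof}
Integrate (\ref{eq:blue}) over $[0,H)$. The second term contributes zero,
because the matching instance has total sum zero. The exceptional heads near
$\tau_j$ cover a height of at most $6kP$, and by Lemma~\ref{lem:address},
\[
 |f(\bz^{j+1})-f(\bz^j)|\le(r+1)\big(Z^2+2^rQ^{g_j+r+1}\big)=O(q^{g_j+r+1}).
\]
So the third term removes an area of at most
\[
  O\Big(P\sum_{g=1}^dq^{d-g+1}q^{g+r+1}\Big)=O(q^{d+2r+2}),
\]
which is less than $W$ for large $q$ by (\ref{eq:sizes}).
\end{proof}

We first show that a perfect matching gives a low packing.

\begin{lemma}\label{lem:yes}
If there is a perfect matching, then $\OPT(L)\le H+2P$. If there is a double
matching, then $\FSP(L)\le H+2P$.
\end{lemma}
\begin{proof}
Given a perfect matching, order the $A_s$ so that their $l$-th elements sum to
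zero for every $l$. We keep the vertical positions of the blueprint and choose
horizontal positions. It suffices to avoid overlaps below height $H$, since no
rectangle starts at or above $H$. For an address $\bu$, let $b(\bu)$ be the
total width of $k$ counter rectangles with digits $u_1,\dots,u_k$. By
(\ref{eq:code}), $b(\bu)$ equals a constant minus $3f(\bu)$.

Push the data columns against the right wall in a fixed order, with the three
head columns leftmost. The widths in the other data columns change only at
multiples of $T$, where all data columns start new rectangles. The three head
columns always start new rectangles together. So every data rectangle gets one
well-defined horizontal position. By Lemma~\ref{lem:rows}(ii), at a height
where the heads have address $\bu$, the data rectangles leave exactly
$[0,b(\bu)]$ free.

Push the counter columns against the left wall in the order $C_1,\dots,C_k$.
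This needs a correction near each $\tau_j$ with $0<j<m$. The columns to the
left of $I_j$ do not change there, and those in $I_j$ all start new rectangles
at $\tau_j$. A column $i>g_j+r$ keeps its width but has to move by
$\delta=b(\bz^{j+1})-b(\bz^j)$. We let it move at a multiple $t_i$ of $p_i$,
defined by $t_{g_j+r}=\tau_j$ and
\[
  t_i=p_i\lfloor t_{i-1}/p_i\rfloor\ \mbox{ if }\delta>0,\qquad
  t_i=p_i\lceil t_{i-1}/p_i\rceil\ \mbox{ if }\delta\le0 .
\]
If $\delta>0$, column $i$ moves right no later than the right edge of column
$i-1$ does. If $\delta\le0$, it moves left no earlier. So the counter columns
do not overlap. Moreover $|t_i-\tau_j|\le2(k-1)P$, so the correction affects
only heights at which the heads are exceptional. At such heights the counter
ends at $b(\bz^j)$ or $b(\bz^{j+1})$, and the data rectangles leave the larger
of these two widths free. At all other heights the counter vector equals the
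address. Hence we have a packing, and its height is at most $H+2P$.

Given a double matching, slice the blueprint. For each $j$, divide the $n$
working intervals into $2n$ intervals of length $T/2$. Rearrange the data
slices within their columns so that each of these intervals carries one triple
of the double matching. By (\ref{eq:blue}) the total width is now at most $W$
at every height, which gives a fractional packing.
\end{proof}

The main step is the converse. It holds even for schedules.

\begin{lemma}\label{lem:no}
If every matching has at most $n-4\Gamma$ triples, then
\[
   \SCH(L)\ge H-1+\frac{m^2}{2(K+1)W}.
\]
\end{lemma}
\begin{proof}
Suppose that some schedule has a smaller height. Round all its starting
heights down to integers. The result is still a schedule, because the
rectangles that now cover $[y,y+1)$, for an integer $y$, all covered the
heights just below $y+1$ before. Its height $H'$ is an integer, and $H'\le2H$
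because $H\ge m^2$. By Lemma~\ref{lem:area}, the unused area is
\[
   E=WH'-\area(L)<\frac{m^2}{2(K+1)}.
\]
Divide $[0,H')$ into {\em rows} of height 1. A row is {\em full} if the
rectangles meeting it have total width $W$, and {\em proper} if they form a
proper set. Widths are integers, so at most $E$ rows are not full. By
Lemma~\ref{lem:rows}(i) and $\Lambda\ge m$, at most $2E/\Lambda<m$ rows are
not proper. A {\em stretch} is a maximal interval of proper rows. There are at
most $m$ stretches.

Every row of a stretch meets exactly one rectangle of each class. So the
rectangles of a class follow each other without gaps, and we have the
following property.
\begin{quote}
$(*)$ Within one stretch, the heights at which rectangles of $C_i$ begin are
congruent modulo $p_i$. The same holds for each class $D_{s,i}$.
\end{quote}

{\em Step 1: the counter changes rarely.} A {\em phase} is a maximal interval
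of rows in a stretch on which the counter vector is constant. Distinct
codewords differ in at least $r+1$ positions. So between consecutive phases of
a stretch, some $r+1$ counter classes all begin new rectangles. For a fixed
set of $r+1$ counter classes, $(*)$ shows that two such heights in one stretch
differ by a multiple of a product of $r+1$ distinct primes, and hence by at
least $P^{r+1}$. A stretch of $\ell$ rows therefore has at most
\[
  1+\binom{k}{r+1}\Big(1+\frac{\ell}{P^{r+1}}\Big)
  \le2^k\Big(1+\frac{\ell}{P^{r+1}}\Big)
\]
phases. The total number of phases is at most
\[
  2^k\Big(m+\frac{2H}{P^{r+1}}\Big)=2^k(1+12\cdot2^r)\,m\le\Gamma m .
\]

{\em Step 2: the labels change on a grid.} Suppose that the triple
$(a_1,a_2,a_3)$ changes between two consecutive rows of a stretch. Both
triples sum to zero, so at least two labels change. Any two changes in the
stretch therefore involve a common index $s$. At both of them, all the classes
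$D_{s,1},\dots,D_{s,r}$ begin new rectangles. By $(*)$, the two heights are
congruent modulo $T$. Hence we can divide each stretch into {\em runs} of
exactly $T$ rows, plus a shorter piece at each end, so that the triple is
constant on every run. Each phase consists of complete runs and fewer than
$2T$ other rows.

{\em Step 3: a good address.} Let $\varphi_j$ be the number of phases with
counter vector $\bz^j$. Let $\nu_j$ be the sum of two quantities: the number
of non-full rows in these phases, and the total height of the parts of heads
with address $\bz^j$ that lie in non-full rows. A row meets at most $K$
rectangles, so
\[
  \sum_j\varphi_j\le\Gamma m,\qquad \sum_j\nu_j\le(K+1)E<m^2/2 .
\]
At most $m/2$ indices have $\varphi_j\ge2\Gamma$, and fewer than $m/2$ have
$\nu_j\ge m$. Fix an index $j$ with
\[
   \varphi_j<2\Gamma,\qquad \nu_j<m\le T .
\]

{\em Step 4: a large matching.} By (\ref{eq:supply}), the heads of $D_{1,1}$
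with address $\bz^j$ and a nonzero label have total height $nT$. More than
$(n-1)T$ of this height lies in full rows. By Lemma~\ref{lem:rows}, each such
row meets only one head of $D_{1,1}$ and has counter vector $\bz^j$. So the
phases with counter vector $\bz^j$ contain more than $(n-1)T$ rows with
$a_1\ne0$. By Step 2 they contain more than $n-1-2\varphi_j$ complete runs
with $a_1\ne0$. The number of these runs is thus at least
$n-2\varphi_j>n-4\Gamma$.

Take the triple of each of these runs. It sums to zero, and its entries are
nonzero by Lemma~\ref{lem:copies}(iii). Suppose that a value $a$ occurs in
position $s$ in more than $\mu_s(a)$ of the triples. The corresponding runs
contain at least
\[
  (\mu_s(a)+1)T-\nu_j>\mu_s(a)T
\]
full rows. By Lemma~\ref{lem:rows}(ii), each of these rows meets a head of
$D_{s,1}$ with label $a$ and address $\bz^j$. This contradicts
(\ref{eq:supply}). So the triples form a matching of size more than
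$n-4\Gamma$, contrary to the hypothesis.
\end{proof}

We return to a strip of width 1 and heights at most 1, and state the main
result.

\begin{theorem}\label{th:hard}
For every fixed $\epsilon\in(0,1/2)$ it is NP-hard to distinguish, given a
list $L$ and a number $N$, between
\[
   \OPT(L)\le N\qquad\mbox{and}\qquad \SCH(L)>N+N^{1/2-\epsilon}.
\]
This holds even if the numbers are written in unary, $N$ exceeds any given
constant, there are only constantly many heights, the widths are bounded below
by a positive constant, and any two heights, as well as any two widths, are
within a factor $1+\epsilon$.
\end{theorem}
\begin{proof}
Given a matching instance in unary, apply Lemma~\ref{lem:copies} and construct
$L$ with $q$ polynomial in the input size. Divide the widths by $W$ and the
heights by $p=\max_ip_i$. Put
\[
  N=(H+2P)/p=\Theta(m^2)=\Theta(q^{2r^2}).
\]
If the given instance has a perfect matching, then $\OPT(L)\le N$ by
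Lemma~\ref{lem:yes}. Otherwise Lemma~\ref{lem:no} and (\ref{eq:sizes}) give
\[
  \SCH(L)-N\ge\frac{m^2}{2(K+1)Wp}-3=\Omega(q^{r^2-6r-1}).
\]
Since $\epsilon r\ge4$, we have $r>8$ and $N^{1/2-\epsilon}=O(q^{r^2-8r})$.
So $\SCH(L)-N>N^{1/2-\epsilon}$ once $q$ exceeds a constant.

All numerators and denominators are polynomial in $q$. There are $k$ heights,
within a factor $1+1/r$ of each other. By (\ref{eq:sizes}), the widths exceed
$1/(K+1)$ and are within a factor $(8K+3)/(8K-3)\le1+1/K$ of each other.
\end{proof}

\begin{corollary}\label{cor:hard}
Unless $P=NP$, neither strip packing nor the scheduling of rigid parallel jobs
admits
\begin{itemize}
\item[(i)] a polynomial-time algorithm with height
$\OPT+O(\OPT^{\alpha}+1)$ for a constant $\alpha<1/2$, or
\item[(ii)] an algorithm, polynomial in the input size and $1/\delta$, with
height $(1+\delta)\OPT+O(\delta^{-\gamma})$ for all $\delta\in(0,1)$ and a
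constant $\gamma<1$.
\end{itemize}
\end{corollary}
\begin{proof}
Since $\SCH(L)\le\OPT(L)$, Theorem~\ref{th:hard} applies to both problems.
Part (i) follows by choosing $\epsilon<1/2-\alpha$. For (ii), assume
$\gamma>0$ and fix a rational $\beta\in(1/2,1)$ with $\beta\gamma<1/2$. Run
the algorithm with $\delta=1/\lceil N^\beta\rceil$. This takes polynomial
time. If the optimum is at most $N$, the height is at most
$N+O(N^{1-\beta}+N^{\beta\gamma})$. Both exponents are below $1/2$, so this
distinguishes the two cases of Theorem~\ref{th:hard} for small $\epsilon$.
\end{proof}

Thus the powers of $\OPT$ in Theorem~\ref{th:alg} and of $1/\epsilon$ in
Corollary~\ref{cor:afptas} are optimal. For the gap of the configuration LP no
complexity assumption is needed.

\begin{theorem}\label{th:gap}
For every $\epsilon\in(0,1/2)$ there are lists $L$ with $\FSP(L)$ arbitrarily
large and
\[
   \OPT(L)\ge\SCH(L)>\FSP(L)+\FSP(L)^{1/2-\epsilon}.
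\]
\end{theorem}
\begin{proof}
Consider the matching instance with the three sets
\[
 \{0,1,100,102,200,203\},\quad\{0,1,-98,-96,-200,-197\},\quad
 \{0,-1,-2,-3,-4,-6\}.
\]
The pairs from the first two sets whose sum lies in $[0,6]$ are those in
\[
 \{0,1\}\times\{0,1\},\qquad \{100,102\}\times\{-98,-96\},\qquad
 \{200,203\}\times\{-200,-197\}.
\]
Their sums are $0,1,1,2$, then $2,4,4,6$, and then $0,3,3,6$. These twelve
pairs give a double matching. A perfect matching would have to pair $\{0,1\}$
with $\{0,1\}$. It would then produce the sum 1 twice or not at all, so none
exists.

Apply Lemma~\ref{lem:copies} and the construction, with $q$ arbitrarily large.
With $N$ as in the proof of Theorem~\ref{th:hard}, Lemmas~\ref{lem:area} and
\ref{lem:yes} give $N-3\le\FSP(L)\le N$, while $\SCH(L)>N+N^{1/2-\epsilon}$.
\end{proof}

\section{Concluding Remarks}
Offline strip packing and bin packing have the same asymptotic ratios
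\cite{HIYZ}, but their additive errors are exponentially far apart. With equal
heights the error is at most polylogarithmic. If the heights may differ by an
arbitrarily small constant factor, its exponent is already $1/2$.

Two questions remain. First, our bounds leave a factor $\OPT^{o(1)}$
undetermined, and we do not know whether an error of $o(\sqrt{\OPT})$ is
possible. Second, to reach the exponent $1/2-\epsilon$ we place about
$16/\epsilon^{2}$ rectangles side by side. It would be interesting to find the
exponent when at most a fixed number of rectangles, for instance three, fit
across the strip.

\newpage
\begin{center}
{\bf Appendix}
\end{center}

\paragraph{Proof of Lemma \ref{lem:copies}.}
Let the old numbers have absolute value at most $a_{\max}$, and put
$Y=3a_{\max}+4\Gamma+1$. For each $v=1,\dots,4\Gamma$, make a copy of the
instance, and add $vY$, $vY^2$ and $-vY-vY^2$ to the elements of its three
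multisets, respectively. The new instance is the union of the copies. Its
elements are nonzero and polynomially bounded, and their total sum is zero.
Property (i) holds copy by copy.

Regard the additional element 0 of $A_s\cup\{0\}$ as the old value 0 in a copy
numbered $v=0$. A triple with old values $x_1,x_2,x_3$ from copies
$v_1,v_2,v_3$ has the sum
\[
   (x_1+x_2+x_3)+(v_1-v_3)Y+(v_2-v_3)Y^2 .
\]
All three coefficients have absolute value less than $Y$. So the sum is zero
only if $x_1+x_2+x_3=0$ and $v_1=v_2=v_3$. This proves (iii). It also shows
that a matching of the new instance splits into matchings of the $4\Gamma$
copies. If none of these can be perfect, we get (ii). \hfill$\Box$

\paragraph{Proof of Lemma \ref{lem:address}.}
List $\{0,\dots,q-1\}^d$ in reflected Gray code order. That is, for each value
$0,\dots,q-1$ of the last coordinate, run through the list for the first $d-1$
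coordinates, alternately forwards and backwards. Consecutive vectors differ by
$\pm1$ in a single coordinate, and coordinate $g$ changes $(q-1)q^{d-g}$
times. Let $g_j$ be the coordinate that changes in step $j$.

Map a vector $(y_1,\dots,y_d)$ to the vector $\bz$ defined by
\[
   \sum_{i=1}^kz_ix^i=(1-x)^r\sum_{g=1}^dy_gx^g .
\]
The map is injective, and $|z_i|\le2^rq$. The polynomial is divisible by
$(1-x)^r$. Applying $(x\frac{d}{dx})^t$ for $t<r$ and setting $x=1$ therefore
gives (\ref{eq:code}). In step $j$ the polynomial changes by
$\pm x^{g_j}(1-x)^r$. Its coefficients have absolute value at most $2^r$ and
vanish outside $\{g_j,\dots,g_j+r\}$. \hfill$\Box$

\end{document}
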